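\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\hV}{\widehat{V}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\ep}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Prym}{Prym}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\disc}{disc}

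\begin{document}
\title{The monodromy groups of Hitchin fibrations for simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the monodromy group of the Hitchin fibration for complex simple groups of every type; it was previously known in type $A$. The kernel of the Abel--Jacobi map on a surface braid group, together with local degenerations of cameral covers, gives a set of generators. We show that they generate an explicit congruence subgroup of a symplectic group.
\end{abstract}
\maketitle

\section{Introduction}

In \cite{Ba}, Baraglia determines the monodromy group of the Hitchin fibration for $SL_n$ and $GL_n$, following work for $n=2$ by Copeland \cite{C1}, Schaposnik \cite{Sc}, and Baraglia and Schaposnik \cite{BS}. To our knowledge this group has not been determined for any simple group outside type $A$. In this paper we determine it in all the remaining types. Our method comes from the work of Walker \cite{W} on strata of quadratic differentials, which builds on \cite{C2}. There one records the zeroes of a differential as a configuration of points, identifies the braids that occur with the kernel of an Abel--Jacobi map, and realizes the transpositions in this kernel by letting zeroes collide. We apply this to the differential of highest degree in the Hitchin base, where each transposition turns out to give one transvection for every root.

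To state the results, let $C$ be a compact Riemann surface of genus $g\ge2$ and let $L$ be a line bundle of even degree $\ell\ge 2g-2$. The main case is $L=K_C$. Let $G$ be a complex simple group with root system $\Phi$, Weyl group $W$, rank $r$, and degrees $d_1\le\dots\le d_r=h$. We assume $h\ge4$, which leaves out only $A_1$ and $A_2$. The Hitchin map \cite{H} sends an $L$-twisted $G$-Higgs bundle to a point of
\[
B=\bigoplus_{i=1}^r H^0(C,L^{d_i}).
\]
Over a dense Zariski open set the components of its fibers are torsors under abelian varieties $\Prym_b$. We write $\Gamma$ for the monodromy group of $H_1(\Prym_b;\Q)$.

We describe $\Gamma$ at a base point $(0,\dots,0,u)$, where $u\in H^0(C,L^h)$ has a set $D$ of $N=h\ell$ simple zeroes. At this point the homology is a Borel--Moore group
\[
H=H_1^{BM}(C\setminus D;\bt).
\]
Here $\bt$ is a local system whose fiber is the rational span of the coroots, and whose monodromy about each point of $D$ is a Coxeter element. Let $(\ ,\ )$ be the invariant form with $(\alpha^\vee,\alpha^\vee)=2$ for long roots $\alpha$. It induces a symplectic form $\ip{\ ,\ }$ on $H$. An arc $\gamma$ joining two points of $D$, and a root $\alpha$ continued along $\gamma$, give a class $\delta=\gamma\otimes\alpha^\vee$ and a transvection
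\begin{equation}\label{eq:T}
T_{\gamma,\alpha}(x)=x+\frac{2\ip{x,\delta}}{(\alpha^\vee,\alpha^\vee)}\,\delta .
\end{equation}

\begin{theorem}\label{thm:gen}
The group $\Gamma$ is generated by the $T_{\gamma,\alpha}$, where $\gamma$ runs over all arcs and $\alpha$ over all roots.
\end{theorem}

To identify this group, let $m\in\{1,2,3\}$ be the ratio of the squared lengths of long and short roots. When $m=1$ every root counts as both long and short. Let $V$ and $V'$ be the lattices in $H$ spanned by the $\gamma\otimes\alpha^\vee$ with $\alpha$ long and with $\alpha$ short, respectively. We construct quadratic forms $q:V\to\F_2$ and $q':V'\to\F_2$ which refine $\ip{\ ,\ }$ and $\frac1m\ip{\ ,\ }$ and take the value $1$ on these spanning classes.

One more structure appears in types $B$ and $C$. Let $E(D)$ be the $\F_2$-vector space of even subsets of $D$ modulo complementation. Sending a spanning class to the endpoints of its arc defines a surjection $V\to E(D)$ in type $C_r$, and a surjection $V'\to E(D)$ in type $B_r$. We regard $B_2=C_2$ as being of both types.

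\begin{theorem}\label{thm:main}
An element $\phi\in\Sp(H)$ lies in $\Gamma$ if and only if the following conditions hold.
\begin{itemize}
\item[(1)] If $x\in H$ and $\ip{x,V'}\subset m\Z$, then $\phi x-x\in V$ and
\[q(\phi x-x)\equiv\ip{x,\phi x-x}\pmod 2.\]
\item[(1$'$)] If $x\in H$ and $\ip{x,V}\subset m\Z$, then $\phi x-x\in V'$ and
\[q'(\phi x-x)\equiv\tfrac1m\ip{x,\phi x-x}\pmod 2.\]
\item[(2)] In type $C_r$, $\phi$ acts on the quotient $E(D)$ of $V$ by a permutation of $D$. In type $B_r$, the same holds for the quotient $E(D)$ of $V'$.
\end{itemize}
In particular, for $E_8$ and $G_2$ the group $\Gamma$ is the stabilizer of $q$ in $\Sp(V)$, and for $F_4$ it is the stabilizer of $q$ and $q'$.
\end{theorem}

The integral homology of $\Prym_b$ is a $\Gamma$-stable lattice in $H$, which depends on the isogeny type of $G$ (see \cite{DP}). Theorem \ref{thm:main} therefore gives the integral monodromy for every isogeny type. It has the following consequences. The third is due to Thaddeus for $SL_2$ and to Baraglia for $SL_n$ (see \cite{Ba}).

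\begin{corollary}\label{cor:main}
\begin{enumerate}
\item $\Gamma$ is a congruence subgroup of $\Sp(V)$, and so is arithmetic.
\item For very general $b$, the Mumford--Tate group of $\Prym_b$ is $\GSp(H)$. Hence $\Prym_b$ has endomorphism ring $\Z$ and Picard number one.
\item The image of the rational cohomology of the moduli space of semistable Higgs bundles in that of a component of a general fiber is spanned by the powers of the polarization.
\end{enumerate}
\end{corollary}

The choice of base point, the passage from arcs to vanishing cycles, and the use of Janssen's theory of vanishing lattices \cite{J} all come from \cite{Ba}, where they are carried out on spectral curves. We work with cameral covers instead, and construct $q$ from the root system alone. When $m>1$ there is a further difficulty: the generators are of two kinds, and Janssen's classification does not apply to $\Gamma$. We treat the two kinds separately and then combine the resulting groups.

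Section \ref{sec:pre} contains background and notation. In Section \ref{sec:aj} we study the braids traced out by the zeroes of $u$, and in Section \ref{sec:loc} we examine a collision of two zeroes. The quadratic forms are constructed in Section \ref{sec:q}. In Section \ref{sec:one} we find the group generated by the transvections of one kind, and in Section \ref{sec:con} we put the two kinds together. The proof of Theorem \ref{thm:gen} is in Section \ref{sec:loc}, and that of Theorem \ref{thm:main} is in Section \ref{sec:con}.

\section{Preliminary Definitions}\label{sec:pre}

Let $\ft$ be the rational span of the coroots, $Y\subset\ft$ the coroot lattice, and $P\supset Y$ the coweight lattice. Basic invariants $p_1,\dots,p_r$ of degrees $d_1,\dots,d_r$ give coordinates on $\ft_\C/W$. The product of all the roots is a reduced polynomial $\disc(p_1,\dots,p_r)$ of weighted degree $|\Phi|=rh$.

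A point $b\in B$ is a section of $(\ft_\C\otimes L)/W$. Pulling back $\ft_\C\otimes L$ gives the \emph{cameral cover} $\tilde C_b\to C$, whose branch points are the zeroes of $\disc(b)$. Let $B^\circ$ be the dense open set where these zeroes are simple. For $b\in B^\circ$ the cover defines a local system $\bt_b$ with fiber $\ft$ on the complement of the branch points, and its local monodromies are reflections. The abelianization theorem \cite{F,DG,N} gives an isomorphism of local systems on $B^\circ$,
\[
H_1(\Prym_b;\Q)\cong H_b:=\big(H_1(\tilde C_b;\Q)\otimes\ft\big)^W\cong H^1(C;j_*\bt_b),
\]
where $j$ is the inclusion of the complement of the branch points. This is all we use about Higgs bundles until the proof of Corollary \ref{cor:main}.

We represent elements of $H_b$ by $1$-chains on $C$ with coefficients in $\bt_b$. Such a chain may end at a branch point if its coefficient there is a multiple of the coroot of the local reflection. The form $\ip{\ ,\ }$ is the intersection number of chains, with coefficients paired by $(\ ,\ )$. It is $1/|W|$ times the corresponding form on $\tilde C_b$.

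\begin{lemma}\label{lem:PL}
Suppose that in a family with parameter $s$ two branch points collide along a segment $\eta$, and that the cameral cover near the collision is a union of copies of $w^2=s-x^2$. Let $\alpha$ be the root of the local reflection. Then the monodromy about $s=0$ is given by \eqref{eq:T} with $\delta=\eta\otimes\alpha^\vee$, or by its inverse.
\end{lemma}

\begin{proof}
Let $\tilde\eta$ be a loop over $\eta$ that is reversed by $s_\alpha$. The vanishing cycles of $\tilde C_b$ are the $|W|/2$ translates $w\tilde\eta$, and $\delta$ lifts to $\sum w\tilde\eta\otimes w\alpha^\vee$. The intersection of an invariant class $x$ with $\tilde\eta$ is a vector of $\ft$ negated by $s_\alpha$, say $k\alpha^\vee$. The Picard--Lefschetz formula adds $\pm k\delta$ to $x$, and $\ip{x,\delta}=k(\alpha^\vee,\alpha^\vee)/2$.
\end{proof}

We need the following facts about lines in the direction of $p_r$.

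\begin{lemma}\label{lem:cox}
\begin{enumerate}
\item The line $p_1=\dots=p_{r-1}=0$ meets the discriminant only at $0$, and the monodromy about $0$ is a Coxeter element $c$. The map $1-c$ is invertible on $\ft$, and $(1-c)P=Y$.
\item For $a\in\C^{r-1}$ outside a proper closed cone $\Xi$, the line $\{a\}\times\C$ meets the discriminant transversally in $r$ points $y_1(a),\dots,y_r(a)$. Fix a disc containing these points, a base point outside it, and a straight path from the base point to the disc. Every reflection of $W$ is the local monodromy along some simple extension of this path, inside the disc, to one of the $y_i(a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first sentence of (1) is in \cite[\S\S3--4]{Sp}. If $c=s_1\cdots s_r$, then $1-c$ sends the $i$th fundamental coweight to $s_1\cdots s_{i-1}\alpha_i^\vee$, and these vectors form a basis of $Y$.

By (1) and homogeneity, $\disc$ is a constant times a monic polynomial of degree $r$ in $p_r$. It is reduced, so its roots are distinct for general $a$. A distinguished system of paths gives a factorization of $c$ into $r$ reflections, and changing the system changes the factorization by Hurwitz moves. These moves act transitively on all such factorizations, and every reflection occurs in one of them \cite[\S1]{Be}.
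\end{proof}

Let $\U\subset H^0(C,L^h)$ be the set of sections with simple zeroes. We write $(0,u)$ for $(0,\dots,0,u)$. For $u\in\U$ with zero set $D$, the cameral cover of $(0,u)$ over $C\setminus D$ is induced from the cyclic cover $w^h=u$. We obtain local systems $\bY\subset\bt$ with fibers $Y\subset\ft$. Their monodromy group is generated by $c$, which is the monodromy about every point of $D$. Set
\[
\hV=H_1^{BM}(C\setminus D;\bY),\qquad H=\hV\otimes\Q .
\]
A \emph{path} will have its ends in $D$ and its interior in $C\setminus D$. An \emph{arc} is an embedded path with distinct ends. Two arcs are \emph{adjacent} if they meet in a single common endpoint and nowhere else.

Since $1-c$ is invertible, an end of a path with coefficient $y$ can be replaced by a small circle with coefficient $\pm(1-c)^{-1}y$. This makes every Borel--Moore cycle compact, and shows that $\ip{\ ,\ }$ is a sum of \emph{local terms}. A transverse crossing contributes $\pm(y,y')$. Two ends at the same point of $D$ contribute $\pm\sigma(y,y')$, where
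\[
\sigma(y,y')=\big((1-c)^{-1}y,\,y'\big)
\]
and the coefficients are compared through the sector running counterclockwise from the first end to the second. Since $c$ is an isometry,
\begin{equation}\label{eq:sigma}
\sigma(y,y')+\sigma(y',y)=(y,y'),\qquad \sigma(y,y)=\tfrac12(y,y).
\end{equation}

\begin{lemma}\label{lem:lat}
The lattice $V$ is $\hV$ modulo torsion. We have
\[
mV\subset V'\subset V,\qquad \ip{V,V}\subset\Z,\qquad \ip{V,V'}\subset m\Z .
\]
\end{lemma}

\begin{proof}
The coroots of the long roots span $Y$, and those of the short roots span a lattice $Y'$ with $mY\subset Y'\subset Y$. Borel--Moore homology is spanned by arcs, because $C$ has a cell decomposition with vertex set $D$ whose edges are arcs. Finally, every local term is a sum of numbers $(\lambda,\alpha^\vee)=\alpha(\lambda)(\alpha^\vee,\alpha^\vee)/2$ with $\lambda\in P$. These are integers, and they are divisible by $m$ when $\alpha$ is short.
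\end{proof}

Define
\[
V^\#=\{x\in H:\ip{x,V}\subset\Z\},\qquad V^{ad}=\{x\in H:\ip{x,V'}\subset m\Z\},
\]
so that $V\subset V^{ad}\subset V^\#$. The lattice $Y'$ with the form $\frac1m(\ ,\ )$ is the normalized coroot lattice of the dual root system, and passing to the dual system does not change any $T_{\gamma,\alpha}$. Thus every statement about $V$ has a \emph{dual statement} about $V'$ with the form $\frac1m\ip{\ ,\ }$. In it, $V^\#$ and $V^{ad}$ are replaced by $V^{ad}$ and $mV^\#$.

\section{Braids of zeroes and the Abel--Jacobi map}\label{sec:aj}

In this section we find the braids that are traced out by loops in $\U$. Let $\Conf_N\subset\Sym^NC$ be the space of reduced divisors of degree $N$, and let $\Br_N=\pi_1(\Conf_N,D)$. Taking zeroes and then line bundles gives maps
\[
\U\to\Conf_N\xrightarrow{AJ}\Pic^N(C),\qquad
\pi_1(\U)\to\Br_N\xrightarrow{AJ_*}H_1(C;\Z).
\]
Our assumptions give $N\ge8(g-1)\ge2g+1$. In particular $L^h$ is very ample, and a general pencil in $|L^h|$ is a \emph{Lefschetz pencil}: it has no base points, and each non-reduced member has one double point and no other multiple point.

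The next statement goes back to Dolgachev and Libgober \cite{DL}. See \cite{Sh} for general line bundles, and \cite{C1,W} for quadratic differentials. We include a proof because $L^h$ need not be general.

\begin{prop}\label{prp:aj}
The image of $\pi_1(\U)$ in $\Br_N$ is $\ker AJ_*$.
\end{prop}

\begin{proof}
The image lies in the kernel because $AJ$ is constant on $\U$. The map $\Sym^NC\to\Pic^N(C)$ is a projective bundle, so every fiber of $\Conf_N\to\Pic^N(C)$ is non-empty, smooth and connected. By \cite[Lemma 1.5]{No}, the fundamental group of a general fiber maps onto $\ker AJ_*$. By Zariski's theorem the same is true of the part of a general line in a general fiber that lies in $\Conf_N$.

A Lefschetz pencil in $|L^h|$ meets the diagonal of $\Sym^NC$ transversally, at smooth points. Its part in $\Conf_N$ is therefore isotopic to that of any nearby line in a nearby fiber. Taking the nearby line to be general, we see that loops in the pencil give all of $\ker AJ_*$. These loops lift to $\U$, which is a $\C^*$-bundle over the set of reduced divisors in $|L^h|$.
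\end{proof}

\begin{lemma}\label{lem:arcs}
The group $\ker AJ_*$ acts transitively on isotopy classes of arcs. Any two arcs are connected, up to isotopy, by a sequence of arcs in which consecutive ones are adjacent.
\end{lemma}

\begin{proof}
The group $\Br_N$ is transitive: move one arc onto the other by an isotopy of $C$, and then move the remaining points in the connected complement of the arc. The stabilizer of an arc maps onto $H_1(C;\Z)$, since we may push a third point around any loop in that complement. This proves the first statement.

Recall that $\Br_N$ is generated by the transpositions along a chain of arcs $\gamma_1,\dots,\gamma_{N-1}$, together with pushes of the last point around $2g$ loops that avoid $\gamma_1$. All these generators fix $\gamma_1$, except the transposition along $\gamma_2$, which takes $\gamma_1$ to an adjacent arc. The second statement now follows from transitivity.
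\end{proof}

\section{Some Local Degenerations}\label{sec:loc}

In this section we compute the monodromy near a collision of two zeroes of $u$, and deduce Theorem \ref{thm:gen}. We first explain why $(0,u)$ can serve as a base point, although it does not lie in $B^\circ$.

Call a closed disc in $C$ a \emph{cluster} for $b\in B^\circ$ if it contains exactly $r$ branch points, all in its interior, and the monodromy around its boundary is a Coxeter element.

\begin{lemma}\label{lem:cluster}
Suppose that all the branch points of $b$ lie in disjoint clusters. Then restriction of chains identifies $H_b$, with its form, with the Borel--Moore homology of the complement of the clusters. In particular, for $u\in\U$ the local system $H_b$ extends to a neighborhood of $(0,u)$ in $B$, with fiber $H$ at $(0,u)$.
\end{lemma}

\begin{proof}
Consider the compactly supported cohomology of $j_*\bt_b$ on the interior of a cluster. It vanishes in degree $0$. It also vanishes in degree $2$, because a Coxeter element has no coinvariants. Its Euler characteristic is $r(1-r)+r(r-1)=0$, so it vanishes in degree $1$ as well. Restriction is therefore an isomorphism. The boundary circles are acyclic, so both forms can be computed with compact cycles outside the clusters.

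For $b\in B^\circ$ near $(0,u)$, the section $\disc(b)$ is close to a constant times $u^r$. Fixed small discs about the points of $D$ are then clusters containing all the branch points, which gives the last statement.
\end{proof}

For $a\in\bigoplus_{i<r}H^0(C,L^{d_i})$ and $\ep>0$, write $a_\ep=(\ep^{d_1}a_1,\dots,\ep^{d_{r-1}}a_{r-1})$.

\begin{lemma}\label{lem:collide}
Let $u_0+su_1$ be a Lefschetz pencil whose member at $s=s_0$ has a double zero $x_0$. Suppose that $a(x)\notin\Xi$ at every zero $x$ of this member. Let $S$ be a small disc about $s_0$, let $s_1\in\partial S$, and let $\gamma$ be the arc that vanishes as $s$ moves radially from $s_1$ to $s_0$. Then for small $\ep$ the monodromy group of the family
\[
b(s)=(a_\ep,\ u_0+su_1),\qquad s\in S,
\]
based at $s_1$, is generated by the $T_{\gamma,\alpha}$ with $\alpha\in\Phi$.
\end{lemma}

\begin{proof}
We may take $s_0=0$. Near $x_0$, trivialize $L$ so that $u_1=1$, and choose a coordinate with $u_0=-x^2$. The functions $y_i(x)=y_i(a(x))$ are holomorphic and distinct there. The branch points of $b(s)$ near $x_0$ are the solutions of
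\[
s=x^2+\ep^h y_i(x),\qquad 1\le i\le r.
\]
Near any other zero of $u_0$ there is one branch point for each $i$, and these are distinct. So $b(s)$ lies in $B^\circ$ except at $r$ critical values $\ep^hy_i(0)+O(\ep^{2h})$. At each of these there is one collision of the kind in Lemma \ref{lem:PL}.

To find the vanishing classes, put $x=\ep^{h/2}X$ and $s=\ep^hz$. After rescaling $L$ by $\ep$, the section $b(s)$ converges as $\ep\to0$ to
\[
X\mapsto\big(a(x_0),\ z-X^2\big).
\]
The critical values $z=y_i(0)$ of this limit are distinct, so we may compute with it. Fix $z_1$ of large modulus, with the same argument as $s_1$. Take a path from $z_1$ to $y_i(0)$ as in Lemma \ref{lem:cox}(2), and let $s_\alpha$ be its reflection. As $z$ moves along this path, the branch points $\pm\sqrt{z-y_i(0)}$ collide. The segment that vanishes is the preimage of the path under $X\mapsto z_1-X^2$. It carries the coefficient $\alpha^\vee$, and it runs straight from a cluster about $\sqrt{z_1}$ to a cluster about $-\sqrt{z_1}$.

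These two clusters persist as $s$ moves radially from $\ep^hz_1$ to $s_1$. By Lemma \ref{lem:cluster} the vanishing class is therefore $\gamma\otimes\alpha^\vee$. A distinguished system of $r$ such paths gives generators of the monodromy group, and by Lemma \ref{lem:cox}(2) every root arises from some path.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
Let $Z$ be the union of those irreducible hypersurfaces in $B\setminus B^\circ$ about which $H_b$ has non-trivial monodromy. Then $H_b$ extends to $B\setminus Z$, with the same monodromy group. By Lemma \ref{lem:cluster}, $Z$ contains no point $(0,u)$ with $u\in\U$. Transport along a path in $\U$ is induced by an isotopy of $C$ that follows the zeroes. It carries the set of classes $\gamma\otimes\alpha^\vee$ belonging to an arc onto the set belonging to the image of that arc. In particular we are free to choose the base point in $\U$.

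Choose general $u_0,u_1\in\U$, and let $u_0+s_ju_1$ be the members of the pencil with a double zero. The hypersurface $Z$ is invariant under weighted scaling, so it has a weighted homogeneous equation $F$, and $F(0,u_1)\neq0$. Hence $F(b+su_1)$ is a polynomial in $s$ whose leading coefficient is a non-zero constant. By the Zariski--van Kampen theorem, for general $b$ the fundamental group of $(b+\C u_1)\setminus Z$ maps onto $\pi_1(B\setminus Z)$.

Take $b=(a_\ep,u_0)$ with $a$ general and $\ep$ small. Each $L^{d_i}$ is globally generated, so the hypothesis of Lemma \ref{lem:collide} holds at every $s_j$. As $\ep\to0$, the roots of $F$ on our line converge to roots of $F$ on the pencil, so they lie in small discs about the $s_j$. By Lemma \ref{lem:collide}, $\Gamma$ is generated by the $T_{\gamma_j,\alpha}$, where the $\gamma_j$ are the vanishing arcs of the pencil transported to $u_0$.

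Now let $\gamma$ be any arc. By Proposition \ref{prp:aj} and Lemma \ref{lem:arcs}, some loop in $\U$ takes $\gamma_1$ to $\gamma$. Its monodromy conjugates the $T_{\gamma_1,\alpha}$ to the $T_{\gamma,\alpha}$, so these also lie in $\Gamma$.
\end{proof}

Walker's generators for $\ker AJ_*$ give a finite version of this theorem, which we record although it is not needed later. Take a graph with vertex set $D$, without loops or double edges, whose complement in $C$ is a disc. Such graphs exist by \cite[Proposition 4.5]{W}. By a theorem of Copeland \cite{C2}, \cite[Theorem 4.2]{W}, the transpositions along the edges generate $\ker AJ_*$.

\begin{corollary}
The group $\Gamma$ is generated by the $T_{e,\alpha}$, where $e$ runs over the edges of such a graph.
\end{corollary}

\begin{proof}
Each edge $e$ vanishes along some path in $\U$. Going around that collision gives a loop whose braid is the transposition along $e$. By Lemma \ref{lem:collide}, its monodromy lies in the group generated by the $T_{e,\alpha}$. By Lemma \ref{lem:arcs}, products of these loops take a given edge to any arc.
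\end{proof}

\section{The quadratic forms}\label{sec:q}

In this section we construct $q$. The dual statement gives $q'$.

\begin{prop}\label{prp:q}
There is a unique function $q:V\to\F_2$ such that
\[
q(x+x')=q(x)+q(x')+\ip{x,x'}\quad\text{and}\quad q(\gamma\otimes y)=\tfrac12(y,y)
\]
for all $x,x'\in V$, all arcs $\gamma$, and all $y\in Y$.
\end{prop}

\begin{proof}
Uniqueness is clear. We first construct $q$ on $\hV$. This group is generated by the symbols $p\otimes y$, where $p$ is a homotopy class of paths. The relations are additivity in $y$, and
\[
p\otimes y+p'\otimes y=(p*p')\otimes y,
\]
where $p'$ starts at the end of $p$ and the junction is rounded off on one side.

For $p$ in general position, let $q(p\otimes y)$ be $\frac12(y,y)$ plus the local terms of $p$ with itself. There is one term for each self-crossing, and one more if the two ends lie at the same point. This is a homotopy invariant modulo $2$. A kink adds the even number $(y,y)$, and the other two Reidemeister moves change nothing. When one end passes across the other, a crossing appears or disappears, and by \eqref{eq:sigma} the term of the two ends changes by the same amount. Extend $q$ to the free abelian group on the symbols by the rule in the statement. The relators lie in the radical of the form, so it suffices to check that $q$ vanishes on each of them.

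For additivity, compute $\ip{p\otimes y,p\otimes y'}$ with a parallel copy of $p$. The two ends of the parallel strands give $\sigma(y,y')+\sigma(y',y)=(y,y')$. This is the cross term of $\frac12(y+y',y+y')$. The remaining terms are the cross terms of the local terms of $p\otimes(y+y')$ with itself.

For concatenation, arrange that no other end lies between the two ends that are joined. Their local term is $\sigma(y,y)=\frac12(y,y)$, which cancels one of the two summands $\frac12(y,y)$. Any other end at the junction pairs with these two ends with opposite signs. All other local terms are the same before and after joining. So $q$ is well defined on $\hV$.

It remains to show that $q$ vanishes on torsion. Since $\hV\cong H^1(C\setminus D;\bY)$, the torsion subgroup is the image of $H^0(C\setminus D;\bt/\bY)=P/Y$. The class $t_\lambda$ of $\lambda\in P$ is obtained by cutting $C$ along arcs until $\lambda$ extends to a flat section, and labelling each cut with the jump across it.

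Choose $\ell$ disjoint discs, each containing $h$ points of $D$. Since $c^h=1$, the monodromy outside the discs is given by a class in $H^1(C;\Z/h)$. Pushing a point of $D$ around a loop, and carrying the discs along, changes this class by the Poincar\'e dual of the loop. So we may assume that the class is zero. (This is a variant of the trivializing disc of \cite{Ba}.) We then cut along a chain of $h-1$ arcs in each disc. This writes $t_\lambda$ as a sum of $\ell$ disjoint copies of one chain. They all have the same value of $q$, and $\ell$ is even, so $q(t_\lambda)=0$.
\end{proof}

\section{Transvections of one kind}\label{sec:one}

Let $\Gamma_1$ be the group generated by the $T_{\gamma,\alpha}$ with $\alpha$ long, and let $\Delta\subset V$ be the union of the $\Gamma_1$-orbits of the corresponding classes $\gamma\otimes\alpha^\vee$. The transvection $x\mapsto x+\ip{x,\delta}\delta$ lies in $\Gamma_1$ for every $\delta\in\Delta$, and $q(\delta)=1$. In this section we determine $\Gamma_1$. We use two known results.

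\begin{theorem}[Janssen {\cite[Theorem 2.5]{J}}]\label{thm:J}
Let $\Lambda$ be a lattice with a non-degenerate alternating form, and let $\Lambda^\#$ be its dual lattice. Suppose that a subset $\Delta$ spans $\Lambda$, contains two elements with pairing $1$, and is a single orbit of the group generated by the transvections in its elements. Then this group contains every symplectic $\phi$ with $(\phi-1)\Lambda^\#\subset2\Lambda$.
\end{theorem}

\begin{theorem}[Shapiro, Shapiro, Vainshtein, Zelevinsky {\cite[\S3.4]{SSVZ}}]\label{thm:S}
Take an $\F_2$-vector space with an alternating form and a basis, and join two basis vectors when their pairing is $1$. Suppose that this graph is connected and contains the Dynkin diagram $E_6$ as an induced subgraph. Then the group generated by the transvections in the basis vectors has exactly two orbits outside the radical.
\end{theorem}

Outside type $C$, the long roots form an irreducible simply laced system of rank at least $2$. In type $C_r$ we may write $Y=\Z^r$, with twice the standard form. The coroots of the long roots are then the $\pm e_i$, and $c$ permutes them in a single cycle, with $c^r=-1$.

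\begin{lemma}\label{lem:orbit}
Join two classes $\gamma\otimes\alpha^\vee$, with $\alpha$ long, when their pairing is $\pm1$. The resulting graph is connected. Hence $\Delta$ is a single orbit, and Theorem \ref{thm:J} applies to $V$.
\end{lemma}

\begin{proof}
Suppose that $\gamma$ and $\gamma'$ are adjacent, and continue $\alpha$ from $\gamma$ to $\gamma'$ through either sector at the common endpoint. By \eqref{eq:sigma} the two classes have pairing $\pm1$. By Lemma \ref{lem:arcs}, every class is therefore connected to a class on one fixed arc $\gamma$. Using both sectors, we also connect $\gamma\otimes\alpha^\vee$ to $\gamma\otimes c\alpha^\vee$. This settles type $C$.

In the other types, take an arc that crosses $\gamma$ once and has different endpoints. The pairing of classes on the two arcs is $\pm(\alpha^\vee,\beta^\vee)$. The graph on the long roots defined by $(\alpha^\vee,\beta^\vee)=\pm1$ is connected and contains a triangle, so any two long roots are joined by a walk of even length. Thus all the classes on $\gamma$ are connected.

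Finally, two classes with pairing $\pm1$ lie in one orbit, since their transvections generate $SL_2(\Z)$ on their span.
\end{proof}

Let $U=V/2V$, let $R$ be its radical, and let $R_0=\{\rho\in R:q(\rho)=0\}$. Write $\bar\Delta$ for the image of $\Delta$ in $U$.

\begin{lemma}\label{lem:mod2}
Outside type $C$, we have $\dim U/R\ge6$ and
\[
\bar\Delta=\{v\in U\setminus R:q(v)=1\}.
\]
In type $C$, we have $R=R_0$ and $U/R=E(D)$, and $\bar\Delta$ is the preimage of the set of two-element subsets of $D$.
\end{lemma}

\begin{proof}
Suppose that $\Phi$ is not of type $C$. Take a chain of five arcs, with the coroot of a long root $\alpha$ continued along one side. Since $N\ge8$, there is a sixth arc, with new endpoints, that crosses the middle arc once and misses the others. Give it the coroot of a long root $\beta$ with $(\alpha^\vee,\beta^\vee)=\pm1$ at the crossing. These six classes have diagram $E_6$, which is non-degenerate modulo $2$.

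By Lemma \ref{lem:orbit} we can enlarge them to a finite subset of $\Delta$ that spans $V$ and has a connected graph. Apply Theorem \ref{thm:S} to the free $\F_2$-space on this subset. The pullback of $q$ is invariant and takes both values outside the radical, so the two orbits are its level sets. Projecting to $U$ gives the claim.

In type $C_r$ we have $Y/(1-c)Y=\F_2$, so there is a boundary map $\partial:\hV/2\hV\to\F_2^D$. Its image is the space of even subsets. Since $(1-c)^{-1}=\frac12(1+c+\dots+c^{r-1})$, every $\sigma(e_i,e_j)$ is odd, while all crossing terms are even. Hence
\[
\ip{x,x'}\equiv|\partial x\cap\partial x'|\pmod2 .
\]
The radical is therefore $\partial^{-1}\{\emptyset,D\}$. For $\lambda\in P\setminus Y$ the torsion class $t_\lambda$ has boundary $(1-c)\lambda\ne0$ at every point, so $\partial t_\lambda=D$. It follows that $U/R=E(D)$ and that $R$ is the image of $\ker\partial$.

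Consider the orbits in $\hV/2\hV$ of the classes $\gamma\otimes e_i$. Their elements have two-element boundaries, since the transvections act on $\F_2^D$ by transpositions. Let $R_1$ be spanned by the sums of two such elements with equal boundary. Modulo $R_1$ there is one class $[ab]$ for each pair in $D$. These classes span, and applying a transvection gives $[ab]+[bd]=[ad]$ for distinct $a,b,d$. So the quotient by $R_1$ has dimension at most $N-1$, and $R_1=\ker\partial$.

Thus $R$ is spanned by elements $\rho=\delta+\delta'$ of the radical with $\delta,\delta'\in\bar\Delta$. Each has $q(\rho)=0$. Each also satisfies $\bar\Delta+\rho=\bar\Delta$, because $\Gamma_1$ fixes $\rho$ and is transitive on $\bar\Delta$.
\end{proof}

Theorem \ref{thm:J} reduces our problem to a finite one. When $V$ is not unimodular, the relevant finite group sees more than the action on $U$, and we now describe it.

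For any $\F_2$-space $U$ with a quadratic form $q$, let $\iota:U\to U^*$ be the map given by the associated bilinear form. Let $\Or(U)$ be the set of $w\in\mathrm{Hom}(U^*,U)=U\otimes U$ such that
\[
q(w\xi)=\xi(w\xi)\quad\text{for all }\xi\in U^*,
\]
with the product $w*w'=w+w'+w\iota w'$. This is a group. Indeed, give $U\oplus U^*$ the non-degenerate form $q(v)+\xi(v)$. Then $\Or(U)$ is the group of isometries that move every vector by an element of $U$, with $w$ moving $(v,\xi)$ by $w(\iota v+\xi)$.

The element $w$ acts on $U$ by $1+w\iota$. If $U$ is non-degenerate, this identifies $\Or(U)$ with the orthogonal group. If $q(\delta)=1$, then $\tau_\delta=\delta\otimes\delta$ lies in $\Or(U)$ and acts on $U$ as the transvection in $\delta$.

\begin{lemma}\label{lem:finite}
Let $U$ be $V/2V$, or its quotient by a subspace of $R_0$. Outside type $C$, the $\tau_\delta$ with $\delta\in\bar\Delta$ generate $\Or(U)$. In type $C$, they generate the subgroup that acts on $E(D)$ by permutations of $D$.
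\end{lemma}

\begin{proof}
The description in Lemma \ref{lem:mod2} passes to the quotient, and we keep the same notation. In particular $\bar\Delta+R_0=\bar\Delta$.

We first show that the $\tau_\delta$ generate a group containing the kernel of $\Or(U)\to\Or(U/R_0)$. Choose a complement $U=U_1\oplus R_0$. By the defining equation, an element of the kernel has the form $e+e^T+n$, with $e\in U_1\otimes R_0$ and $n\in R_0\otimes R_0$. The component $e$ is additive under $*$, and when $e=0$ the tensor $n$ is alternating. For $\delta\in\bar\Delta$ and $\rho\in R_0$ we have
\[
\tau_{\delta+\rho}*\tau_\delta=\delta\otimes\rho+\rho\otimes\delta+\rho\otimes\rho .
\]
Since $\bar\Delta$ spans $U$, products of these elements realize every $e$. The commutator of the elements belonging to $(\delta,\rho)$ and $(\delta',\rho')$ is
\[
\ip{\delta,\delta'}\,(\rho\otimes\rho'+\rho'\otimes\rho),
\]
and such tensors span the alternating ones. This proves the claim, so we may assume that $R_0=0$.

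In type $C$ we now have $U=E(D)$, and the $\tau_\delta$ are the transpositions. Outside type $C$, if $R=0$, we use the fact that an orthogonal group over $\F_2$ in dimension at least $6$ is generated by its transvections \cite{Di}.

Suppose finally that $R=\{0,\rho\}$ with $q(\rho)=1$. The $\tau_\delta$ induce all the transvections of $U/R$, and these generate $\Sp(U/R)$. If $w$ acts trivially on $U/R$, then it acts trivially on $U$, because it preserves $q$. So $w\xi=\xi(\rho)v$ for some $v$, and the defining equation forces $v\in R$. It remains to obtain $\tau_\rho$. Choose a $4$-dimensional subspace containing $\rho$ on which the bilinear form vanishes. Its eight vectors with $q=1$ form an affine space of dimension $3$, and a polynomial of degree at most $2$ sums to zero over such a space. Hence the product of the eight $\tau_\delta$ is trivial. Seven of these $\delta$ lie in $\bar\Delta$, and the eighth is $\rho$.
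\end{proof}

For $\phi\in\Sp(V)$ and $x\in V^\#$ with $\phi x-x\in V$, put
\[
\kappa_\phi(x)=q(\phi x-x)+\ip{x,\phi x-x}\in\F_2 .
\]
Expanding $q$, and using that $\phi$ is symplectic, gives
\begin{equation}\label{eq:kappa}
\kappa_\phi(x+x')=\kappa_\phi(x)+\kappa_\phi(x'),\qquad
\kappa_{\phi\psi}(x)=\kappa_\phi(\psi x)+\kappa_\psi(x)
\end{equation}
whenever the right sides are defined.

\begin{prop}\label{prp:one}
Let $\phi\in\Sp(H)$ satisfy $(\phi-1)V^\#\subset V$ and $\kappa_\phi=0$ on $V^\#$. In type $C$, assume also that $\phi$ acts on the quotient $E(D)$ of $V$ by a permutation of $D$. Then $\phi\in\Gamma_1$.
\end{prop}

\begin{proof}
Identify $V^\#/2V^\#$ with $U^*$. For $\phi$ satisfying the first two hypotheses, $\phi-1$ induces an element of $\Or(U)$. This defines a homomorphism, which sends the transvection in $\delta\in\Delta$ to $\tau_\delta$. By Lemma \ref{lem:finite}, after multiplying $\phi$ by an element of $\Gamma_1$ we may assume that $(\phi-1)V^\#\subset2V$. Now apply Theorem \ref{thm:J}.
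\end{proof}

\section{Conclusion}\label{sec:con}

We now combine the two kinds of generators. Let $\Gamma_1'$ be the group generated by the $T_{\gamma,\alpha}$ with $\alpha$ short. The dual statements of Section \ref{sec:one} apply to it.

\begin{lemma}\label{lem:unimod}
In types $E_8$, $F_4$ and $G_2$ we have $V^\#=\frac1mV'$ and $V^{ad}=V$.
\end{lemma}

\begin{proof}
In these types $P=Y$. So $1-c$ has determinant $\pm1$ and is invertible on every $c$-stable lattice. Small circles about the points of $D$ are then acyclic with integral coefficients. By Poincar\'e duality, $V^\#$ is the image of the Borel--Moore homology with coefficients in the dual lattice of $Y$. The weight lattice equals the root lattice, so this dual lattice is $\frac1mY'$. The second equality follows from the first.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\G$ be the set of $\phi$ satisfying the conditions of the theorem. Condition (1) says that $(\phi-1)V^{ad}\subset V$ and that $\kappa_\phi=0$ on $V^{ad}$. Condition (1$'$) is the dual statement. Elements of $\G$ preserve $V$ and $V'$, and by \eqref{eq:kappa} the set $\G$ is closed under products.

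We first show that $\Gamma\subset\G$. Let $\phi=T_{\gamma,\alpha}^{\pm1}$ and $\delta=\gamma\otimes\alpha^\vee$. For $x\in V^{ad}$ we have $\phi x-x=k\delta$ with $k\in\Z$. Both $q(k\delta)$ and $\ip{x,k\delta}$ are congruent to $k^2(\alpha^\vee,\alpha^\vee)/2$. This gives (1), and (1$'$) is dual. In type $C$, $\phi$ acts on $E(D)$ by a transposition if $\alpha$ is long. It acts trivially if $\alpha$ is short, since then $\delta\in V'$ lies in the radical modulo $2$. This and its dual give (2). Theorem \ref{thm:gen} now shows that $\Gamma\subset\G$.

Conversely, let $\phi\in\G$. We are free to multiply $\phi$ by elements of $\Gamma$, and we aim to reach the hypotheses of Proposition \ref{prp:one}. If $m=1$, then $V^{ad}=V^\#$ and they already hold.

\emph{Suppose that $m=3$.} By Lemma \ref{lem:unimod}, the form $\frac13\ip{\ ,\ }$ makes $V'/3V\cong V^\#/V$ a symplectic space over $\F_3$. By Theorem \ref{thm:J} for $V'$, the group $\Gamma_1'$ contains
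\[
x\mapsto x+\tfrac23\ip{x,v}v
\]
for every $v\in V'$. These maps generate the symplectic group of $V'/3V$, so we may assume that $(\phi-1)V^\#\subset V$. The additive function $\kappa_\phi$ vanishes on $V$, which has odd index in $V^\#$. So it vanishes on $V^\#$, and $\phi\in\Gamma_1$.

\emph{Suppose that $m=2$.} Let $Q=V'/2V$. By Lemma \ref{lem:lat}, $2V$ lies in the radical of $\frac12\ip{\ ,\ }$ on $V'$ modulo $2$. Also $q'(\gamma\otimes2y)=(y,y)\equiv0$ for $y\in Y$. Hence $q'$ descends to $Q$, and the dual of Lemma \ref{lem:finite} applies to $Q$.

The form $\frac12\ip{\ ,\ }$ identifies $Q^*$ with $2V^\#/2V^{ad}$. By (1$'$), $\phi-1$ maps $2V^\#$ into $V'$. By (1), it maps $2V^{ad}$ into $2V$. So it induces a map $Q^*\to Q$, and this map lies in $\Or(Q)$ by the congruence in (1$'$). We obtain a multiplicative map $\G\to\Or(Q)$, which sends the transvection of a short root to the corresponding $\tau_\delta$. By Lemma \ref{lem:finite}, together with condition (2) in type $B$, the sets $\G$ and $\Gamma_1'$ have the same image. We may therefore assume that the image of $\phi$ is trivial, which means that
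\[
(\phi-1)V^\#\subset V .
\]

Now $\kappa_\phi$ is additive on $V^\#$, so $\kappa_\phi(x)\equiv\ip{x,v}$ for some $v\in V$. It vanishes on $V^{ad}$, whose dual lattice is $\frac12V'$, so $v\in V'$. Let
\[
\psi(x)=x+\ip{x,v}v .
\]
Then $(\psi-1)V^{ad}\subset2V'$, so $\psi\in\Gamma_1'$ by Theorem \ref{thm:J} for $V'$. Moreover $(\psi-1)V^\#\subset V$. The form $q$ is additive on $V'$ and vanishes on its spanning classes, so $q(v)=0$ and $\kappa_\psi(x)\equiv\ip{x,v}$. By \eqref{eq:kappa},
\[
\kappa_{\phi\psi}(x)\equiv\ip{\psi x,v}+\ip{x,v}\equiv0 .
\]
Since $\phi\psi\in\G$ also satisfies (2), Proposition \ref{prp:one} gives $\phi\psi\in\Gamma_1$. This proves that $\G=\Gamma$.

In types $E_8$, $F_4$ and $G_2$, Lemma \ref{lem:unimod} shows that (1) says that $\phi$ preserves $V$ and $q$, and that (1$'$) says that $\phi$ preserves $V'=mV^\#$ and $q'$. When $m$ is odd, $q'$ is the restriction of $q$. This gives the last assertion.
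\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The group $\Gamma$ preserves $V$ and contains every symplectic $\phi$ with $(\phi-1)V^\#\subset2V$. This gives (1), and shows that every subgroup of finite index in $\Gamma$ is Zariski dense in $\Sp(H)$. Some such subgroup lies in the Mumford--Tate group of a very general fiber \cite[Proposition 7.5]{De}, which gives (2).

For (3), a class restricted from the moduli space is fixed by a subgroup of finite index in $\Gamma$. The invariants of $\Sp(H)$ in $\bigwedge^\bullet H^*$ are spanned by the powers of the symplectic form. All these powers occur, because an ample class on the moduli space restricts to a non-zero invariant class of degree $2$.
\end{proof}

For a reductive group, $B$ is a product over the simple factors and the center, and the center contributes no monodromy. So Theorem \ref{thm:main}, together with \cite{Ba} for factors of type $A_1$ and $A_2$, determines the monodromy group of Hitchin's integrable system for every complex reductive group.

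Two questions are left open here. First, the parity of $\ell$ was used only to show that $q$ vanishes on torsion. Thus Theorem \ref{thm:gen} holds for odd $\ell$ as well, but Theorem \ref{thm:main} needs modification, as \cite{Ba} shows for $SL_n$ with $n$ even. Second, we have described the image of $\pi_1(B^\circ)\to\Sp(H)$, and our method gives no description of its kernel.

\end{document}
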